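\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\ba}{{\bf a}}
\newcommand{\bb}{{\bf b}}
\newcommand{\bc}{{\bf c}}
\newcommand{\bx}{{\bf x}}
\newcommand{\by}{{\bf y}}
\newcommand{\btwo}{{\bf 2}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\kdots}{,\ldots,}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
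\DeclareMathOperator{\pr}{pr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title[A subexponential bound for unit equations]{A subexponential bound for equations in two unknowns from a multiplicative group in a function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $0$, and $K$ a transcendental extension of $k$, of any transcendence degree. By the rank of an abelian group $A$ we mean $\dim_\Q A\otimes\Q$. Let $\Gamma$ be a subgroup of $(K^*)^2$ with
\begin{equation}\label{1.1}
(k^*)^2\subset\Gamma,\qquad \rank\big(\Gamma/(k^*)^2\big)=r<\infty .
\end{equation}
Given $a_1,a_2\in K^*$, we study the equation
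\begin{equation}\label{1.2}
a_1x_1+a_2x_2=1\quad\mbox{in $(x_1,x_2)\in\Gamma$.}
\end{equation}
A solution is called \emph{non-constant} if $a_1x_1\notin k$. The other solutions lie in a single coset of $(k^*)^2$.

Evertse and Zannier \cite{EZ}, building on \cite{BMZ,Za}, proved that \eqref{1.2} has at most $3^r$ non-constant solutions. This is a special case of their function field version of the theorem of Evertse, Schlickewei and Schmidt \cite{ESS} on linear equations in any number of unknowns. These bounds are exponential in the rank, as are those of Beukers and Schlickewei \cite{BS} and of Amoroso and Viada \cite{AV}. Recently, Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} showed that for subgroups of $\R^*$ and sufficiently many unknowns, exponential growth does occur.

We show that it does not occur for equation \eqref{1.2}.

\begin{theorem}
For every $\eps>0$ there is a number $c(\eps)$, depending only on $\eps$, with the following property. Let $k$ be an algebraically closed field of characteristic $0$, let $K$ be a transcendental extension of $k$, let $a_1,a_2\in K^*$, and let $\Gamma$ satisfy \eqref{1.1}. Then equation \eqref{1.2} has at most
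\[
c(\eps)\,e^{\eps r}
\]
non-constant solutions.
\end{theorem}

Like the bound $3^r$, this depends on the rank alone. No assumption is made on the genus of $K$, on the heights of the solutions, or on the number of places at which elements of $\Gamma$ have zeros or poles. Two limitations should be stated. Our proof is by contradiction and does not give $c(\eps)$ explicitly, and it is confined to two unknowns. In the opposite direction, the functions $(\beta-\gamma)(z-\alpha)/(\beta-\alpha)(z-\gamma)$, with $\alpha,\beta,\gamma$ from a finite subset of $k$, show that there can be $\gg r^3$ solutions. We do not know whether a polynomial bound holds.

Suppose now that $K$ is a function field in one variable over $k$, that $S$ is a set of $s\geq1$ places of $K$, and that $O_S$ is the ring of $S$-integers. Evertse \cite{Ev} bounded the number of non-constant solutions of \eqref{1.2} in $(O_S^*)^2$ by $2\cdot7^{2s}$. Our Theorem gives $e^{o(s)}$, uniformly in $K$. It has a similar consequence for Thue--Mahler equations.

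\begin{corollary}
Let $K$ and $S$ be as just described. Let $G\in O_S[X,Y]$ be a binary form of degree $m$ which has, over $\ov K$, three pairwise non-proportional linear factors $L_1,L_2,L_3$, scaled so that $L_1+L_2=L_3$. Then for every $\eps>0$, the solutions of
\[
G(X,Y)\in O_S^*\quad\mbox{in $X,Y\in O_S$ with $L_1(X,Y)/L_3(X,Y)\notin k$}
\]
give at most $c(m,\eps)e^{\eps s}$ ratios $X:Y$, where $c(m,\eps)$ depends only on $m$ and $\eps$.
\end{corollary}

The proofs in \cite{BMZ,Za,EZ} apply B\'ezout's theorem to equations coming from Wronskians. Ours is arithmetic. We move all the solutions to one curve over a number field and consider their absolute values at all places at once. The arithmetic Hodge index theorem yields a Poincar\'e inequality on the resulting amoebas and tropical curves. From this we deduce that for a random solution, the logarithmic absolute values and their derivatives at a typical point are, after a mild conditioning, sums of independent terms of a very special shape. The equation permits this only if there are few solutions.

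Several ideas are borrowed. The passage from an index theorem to a Poincar\'e inequality goes back to Hilbert's proof of the Brunn--Minkowski inequality. Lemma 3 was suggested by the theorem of Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ} on the multiplicity of the second eigenvalue of a graph. The conditioning is Eldan's stochastic localization \cite{El}, in the form given in \cite{EM}; a related use of reweighting for quadratic equations appears in \cite{BKS}. The stabilizer argument in Lemma 6 is of a kind used in geometric Littlewood--Offord theory \cite{FKS}, and the choice of norm in Section 4 is a variant of Lewis's lemma \cite{Le}.

Sections 2 and 3 contain auxiliary results on curves and on random vectors. They are combined in Section 4 into a Proposition on large sets of solutions. The Theorem is proved for curves over $\Qb$ in Section 5, and in general in Section 6. The Corollary follows in Section 7.

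\section{Results for curves over number fields}

Let $C$ be a smooth, projective, geometrically connected curve over a number field $F$, which we enlarge whenever convenient. For $a\in F(C)^*$ we write $\ba$ for its image in the real vector space $F(C)^*\otimes\R$, written additively. Bold letters also denote arbitrary elements of this space. The degree extends to a seminorm $\deg\ba=\frac12\sum_P|\ord_P\ba|$. Constants implied by $\ll$ and $\asymp$ never depend on $C$ or $F$.

Take finitely many functions in $F(C)^*$, and let $S$ be the set of their zeros and poles. Let $V$ be a real vector space with a basis indexed by these functions. We map $V$ to $F(C)^*\otimes\R$ in the obvious way, allowing a kernel, and we view elements of $V$ as linear functions on $V^*$.

For an infinite place $v$ of $F$, let $\Omega_v$ be the Riemann surface of $C\setminus S$ at $v$. For a finite place $v$, let $\Omega_v$ be a skeleton of $C\setminus S$ at $v$; this is a metric graph with an infinite ray for each point of $S$. On the disjoint union $\Omega$ of the $\Omega_v$ define
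\[
\ell:\Omega\to V^*,\qquad \ell(z)(\ba)=\log|a(z)|_v\quad(z\in\Omega_v).
\]
This map is harmonic. On a graph, this means that it is affine on edges and that the outgoing slopes at a vertex add up to $0$. Near $P\in S$ it equals $-\log|t|_v\cdot\ell_P+O(1)$, where $t$ is a local parameter and $\ell_P=-\ord_P$.

On a Riemann surface with local coordinate $t_1+it_2$, put $\nabla=\partial_1-i\partial_2$ and $d\omega=dt_1dt_2/2\pi$. Thus $\nabla\log|a|$ is the logarithmic derivative of $a$. On a graph, let $\nabla$ be the derivative along an edge and $d\omega$ the length. In both cases we weight $d\omega$ by $[F_v:\Q_v]/[F:\Q]$. We fix coordinates and orientations in some measurable way; the integrals below do not depend on them.

We use the intersection product of integrable adelic $\R$-divisors on $C$, divided by $[F:\Q]$. We need the following standard facts \cite{Zh,Mo,CT,YZ}.
\begin{itemize}
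\item The product is symmetric and bilinear, and vanishes on principal divisors.
\item The number $\ov D\cdot\ov D'$ is the height of $D$ with respect to $\ov D'$, plus the sum over all places of the integrals of the Green function of $\ov D$ against the curvature measure of $\ov D'$. In particular, it is $\geq0$ if $\ov D$ is effective and $\ov D'$ is nef.
\item (Hodge index theorem.) If $\deg D=0$, then $\ov D\cdot\ov D\leq0$.
\end{itemize}

All functions $f,g,h$ on $V^*$ below are positively homogeneous of degree $1$. If $f$ is convex, let $\ov D_f$ be the divisor $\sum_Pf(\ell_P)P$ with Green function $f\circ\ell$. At finite places, this function is extended to the Berkovich curve through the retraction to the skeleton. Then $\ov D_f$ is nef, since $f\circ\ell$ is subharmonic and since, by convexity and the product formula, all heights are non-negative. We put $[f,g]=\ov D_f\cdot\ov D_g$, and extend this to differences of convex functions. These include all functions which are smooth away from $0$.

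Linear functions lie in the kernel of this form. For convex $g$, the number $[f,g]$ is monotone in $f$, and it is $\geq0$ if $f$ is convex too. By the Hodge index theorem, the form is negative semi-definite on the orthogonal complement of any $h$ with $[h,h]>0$. Decomposing along $h$, we get
\begin{equation}\label{2.1}
[f,g]\,[h,h]\leq2[f,h]\,[g,h]\quad\mbox{for convex $f,g,h$.}
\end{equation}

Put $\ba^+=\max(\ba,0)$ and $M(\ba,\bb)=[\ba^+,\bb^+]$. For $a,b\in F(C)^*$ we also write $M(a,b)$; this is the intersection number of the pull-backs under $a$ and $b$ of $\mathcal O(1)$ with the metric of the Weil height. So $M$ is a seminorm in each variable, $M(\ba,\ba)=0$, and for a constant $c$ of height $h(c)$ we have $M(c,a)=h(c)\deg a$. Comparing Green functions gives
\begin{equation}\label{2.2}
M(a\pm b,c)\leq M(a,c)+M(b,c)+\deg c .
\end{equation}
For $\ba,\bb$ of positive degree put
\[
\rho(\ba,\bb)=\big(M(\ba,\bb)/\deg\ba\deg\bb\big)^{1/2}.
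\]
Then $-2\rho(\ba,\bb)^2$ is the self-intersection of $\ba^+/\deg\ba-\bb^+/\deg\bb$, which has degree $0$. Hence $\rho$ is a pseudo-metric (compare \cite{Fi}). By continuity it follows that for all $\ba,\bb,\bc$,
\begin{equation}\label{2.3}
M(\ba,\bb)\deg\bc\leq2M(\ba,\bc)\deg\bb+2M(\bb,\bc)\deg\ba .
\end{equation}

From now on, $y$ and $y'$ stand for $1-x$ and $1-x'$. Primes never denote derivatives of functions on $C$.

\begin{lemma}
Let $x\neq x'$ be non-constant functions on $C$, and put $a=x'/x$, $b=y'/y$. Then
\[
M(x,y)\leq\deg x\leq\deg a+2\deg b,\qquad M(x,x')\ll M(a,b)+\deg x+\deg x'.
\]
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{2.2}. From $ax+by=1=x+y$ we get $x=(1-b)/(a-b)$ and $x'=ax$. This gives the second inequality. It also shows that $M(x,c)$ and $M(x',c)$ are $\ll M(a,c)+M(b,c)+\deg c$ for every $c$. Apply this to $M(x,x')$, and then to $M(x',a)$ and $M(x',b)$.
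\end{proof}

Let $N=\|\cdot\|$ be a Euclidean norm on $V^*$ with $[N,N]>0$, extended to a Hermitian norm on $V^*\otimes\C$. Where $\ell\neq0$, let $\nabla\ell^\perp$ be the component of $\nabla\ell$ orthogonal to $\ell$, and put
\[
d\nu=\frac{\|\nabla\ell^\perp\|^2\,d\omega}{[N,N]},\qquad
\theta=\frac{\ell}{\|\ell\|},\qquad
\zeta=\frac{\nabla\ell^\perp}{\|\nabla\ell^\perp\|}.
\]
We write $\E_\nu$ for integration against $\nu$. If $\Phi$ is a smooth real function on the unit sphere, then $\Phi_\zeta$ denotes its derivative at $\theta$ in the complex direction $\zeta$. For $\ba,\bb\in V$ put
\begin{equation}\label{2.4}
p=(\theta(\ba),\theta(\bb)),\qquad q=(\zeta(\ba),\zeta(\bb)),\qquad J(\ba,\bb)=p_1q_2-p_2q_1 .
\end{equation}

\begin{lemma}
The measure $\nu$ has total mass $1$, and $[f,N]=[N,N]\,\E_\nu f(\theta)$. Further, for $\Phi$, $\ba$, $\bb$ as above and $0<\tau\leq1$,
\begin{gather}
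\E_\nu\,\Phi(\theta)\theta(\ba)=\E_\nu\,{\rm Re}\,\Phi_\zeta\ov{\zeta(\ba)},\label{2.5}\\
\E_\nu\Phi^2-(\E_\nu\Phi)^2\leq\E_\nu|\Phi_\zeta|^2,\label{2.6}\\
\E_\nu\frac{\tau^2|\zeta(\ba)|^2}{\tau^2+\theta(\ba)^2}\leq2\tau\,\E_\nu|\theta(\ba)|,\label{2.7}\\
\frac18\,\E_\nu\frac{|J(\ba,\bb)|^2}{1+|p|^2}\leq\frac{M(\ba,\bb)}{[N,N]}\leq
\tau^{-2}\E_\nu|J(\ba,\bb)|^2+\tau^2+4\tau\,\E_\nu|p| .\label{2.8}
\end{gather}
\end{lemma}

\begin{proof}
Let $g$ be smooth away from $0$, and let $P\in S$. If we subtract from $g$ its differential at $\ell_P$, then the Green function tends to $0$ at $P$, at every place. So $P$ has height $0$ with respect to $\ov D_g$. The curvature measure of $\ov D_g$ is the Laplacian of $g\circ\ell$ (see \cite{Th} for the finite places). Since $\ell$ is harmonic and $f(0)=0$, we obtain
\begin{equation}\label{2.9}
[f,g]=\int_{\ell\neq0}f(\ell)\,{\rm Hess}\,g(\ell)(\nabla\ell,\ov{\nabla\ell})\,d\omega .
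\end{equation}
Let $\Phi,\Psi$ be the restrictions of $f,g$ to the sphere, and $\Psi_{\zeta\bar\zeta}$ the spherical Hessian of $\Psi$ at $(\zeta,\bar\zeta)$. Then \eqref{2.9} reads $[f,g]=[N,N]\,\E_\nu\Phi(\Psi+\Psi_{\zeta\bar\zeta})$. Taking $g=N$ gives the first two assertions. The symmetry $[N,g]=[g,N]$ now shows that $\E_\nu\Psi_{\zeta\bar\zeta}=0$ for every $\Psi$. Applying this to $\Phi^2$, we find
\[
[f,f]=[N,N]\,\E_\nu(\Phi^2-|\Phi_\zeta|^2).
\]
Polarizing and using $[f,\ba]=0$, we get \eqref{2.5}. The inequality $[f,f][N,N]\leq[f,N]^2$ gives \eqref{2.6}. For \eqref{2.7}, take $\Phi=\tau\arctan(\theta(\ba)/\tau)$ in \eqref{2.5}.

Finally, for $f=(\ba^2+\bb^2+\tau^2N^2)^{1/2}$, formula \eqref{2.9} gives
\[
\frac{[f,f]}{[N,N]}=\tau^2+\E_\nu\frac{|J(\ba,\bb)|^2+\tau^2|q|^2}{|p|^2+\tau^2}.
\]
By monotonicity, $M(\ba,\bb)\leq[f,f]\leq8M(\ba,\bb)+o(1)$ as $\tau\to0$. Together with \eqref{2.7}, this yields \eqref{2.8}.
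\end{proof}

The next lemma is the point at which the Hodge index theorem enters decisively. The estimate $\E_\nu|J|^2\leq\delta$ would be trivial.

\begin{lemma}
With the notation \eqref{2.4}, suppose that $|p|\leq1$ and $\E_\nu|p|^2\leq\delta\leq\frac12$. Then $\E_\nu|J(\ba,\bb)|^2\ll\delta/(\log\delta)^2$.
\end{lemma}

\begin{proof}
Put $t=|p|$ and $J=J(\ba,\bb)$. Where $t\neq0$ we have $|q|^2=|t_\zeta|^2+|J|^2/t^2$. By \eqref{2.5}, $\E_\nu|q|^2=\E_\nu t^2\leq\delta$. Choose a smooth function $\chi$ with values in $[0,1]$, equal to $0$ for $t\leq\delta^{1/4}$ and to $1$ for $t\geq\delta^{1/8}$, and with $t\chi'(t)\ll1/|\log\delta|$. Apply \eqref{2.5} to $\chi(t)^2p_1$ and $\ba$, then to $\chi(t)^2p_2$ and $\bb$, and add. This gives
\[
\E_\nu\chi^2t^2=\E_\nu\big(\chi^2|q|^2+2t\chi\chi'|t_\zeta|^2\big).
\]
So for $\Phi=t\chi(t)$, inequality \eqref{2.6} becomes
\[
\E_\nu\frac{\chi^2|J|^2}{t^2}\leq\E_\nu(t\chi')^2|t_\zeta|^2+(\E_\nu\Phi)^2
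\ll\frac{\delta}{(\log\delta)^2}+\delta\,\nu(t>\delta^{1/4}).
\]
Here $\nu(t>\delta^{1/4})\leq\delta^{1/2}$. This deals with the set $t\geq\delta^{1/8}$. On its complement, $|J|^2\leq\delta^{1/4}|q|^2$.
\end{proof}

\begin{lemma}
For every $B\geq1$ there is $\eta_0>0$, depending only on $B$, such that no $d>0$ and $a_1,a_2,b_1,b_2\in F(C)^*$ satisfy all of
\begin{gather*}
d/B\leq\deg(s_1\ba_1+s_2\ba_2)\leq Bd\quad\mbox{for all real $s_1,s_2$ with $s_1^2+s_2^2=1$,}\\
\deg(\ba_i-\bb_i)\leq\eta_0d\quad(i=1,2),\qquad M(a_1,a_2)+M(b_1,b_2)<\eta_0M(a_1,b_1).
\end{gather*}
\end{lemma}

\begin{proof}
Suppose we have a sequence of examples with $B$ fixed and $\eta_0\to0$. Put $\Lambda=M(a_1,b_1)$ and $\bc_i=\ba_i-\bb_i$. By \eqref{2.3}, all $M(a_i,b_j)$ are $\ll\Lambda$. Hence $M(\bc_i,\ba_1)\ll\Lambda$, and by \eqref{2.3} again, $M(\bc_1,\bc_2)=o(\Lambda)$. Let $V$ have a basis indexed by the four functions, and let $N$ be the standard norm. Then $[N,N]\asymp\Lambda$. By \eqref{2.8}, the three quantities $J(\ba_1,\ba_2)$, $J(\bb_1,\bb_2)$, $J(\bc_1,\bc_2)$ tend to $0$ in $L^2(\nu)$.

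Write $\theta=(\alpha,\beta)$ with $\alpha,\beta\in\R^2$, and $\zeta=(\dot\alpha,\dot\beta)$ with $\dot\alpha,\dot\beta\in\C^2$. Put $G=\alpha\alpha^T+\beta\beta^T$. We claim that if the three quantities vanish, then $\det G=0$ and $G_\zeta=0$. Indeed, in that case $\det(s\alpha+t\beta,s\dot\alpha+t\dot\beta)=0$ for all $s,t$. If $\alpha,\beta$ were independent, this would force $\zeta$ to be a multiple of $\theta$, which it is not. So they are dependent, and after a rotation of the pair $(\alpha,\beta)$, which does not change $G$, we may assume $\beta=0$. Then $\dot\alpha$ is both parallel and orthogonal to $\alpha$. So $\dot\alpha=0$, which proves the claim.

The pairs $(\theta,\zeta)$ range over a fixed compact set. Therefore $\det G$ and $G_\zeta$ tend to $0$ in $L^2(\nu)$. By \eqref{2.6}, along a subsequence $G$ tends in $L^2(\nu)$ to a constant singular matrix. Let $(s_1,s_2)$ be a unit vector in its kernel, and put $\ba=s_1\ba_1+s_2\ba_2$. Then $\E_\nu\theta(\ba)^2\to0$, so $[\ba^+,N]=o(\Lambda)$. Hence $M(\ba,\ba_1)$ and $M(\ba,\bb_1)$ are $o(\Lambda)$. Since $\deg\ba\geq d/B$, inequality \eqref{2.3} gives $\Lambda=o(\Lambda)$, a contradiction.
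\end{proof}

\section{Results for random vectors}

Let $u=(\bx,\by)$ be a random vector in $\R^n\oplus\R^n$ taking finitely many values. Let $W_t$ be an independent standard Brownian motion in $\R^{2n}$, and put $Y=Y_t=tu+W_t$. The conditional law $\mu_Y$ of $u$ given $Y$ is proportional to the law of $u$ multiplied by $\exp(Y\cdot u-t|u|^2/2)$. Denote its mean by $m$ and its covariance matrix by $\Sigma=\Sigma(Y)$. We use the standard identities \cite{El,EM,GSV}
\begin{equation}\label{3.1}
d\Sigma=\sum_i\partial_i\Sigma\,d\tilde W_i-\Sigma^2dt,\qquad
I(u;Y_t)=\frac12\int_0^t\E|u-m_s|^2\,ds .
\end{equation}
Here $\partial_i$ is the derivative in $Y$, the process $\tilde W$ is another Brownian motion, and $I$ is the mutual information.

For $w\in\R^{2n}$, let $\varrho_w$ be the density of the law of $Y+w$ with respect to that of $Y$. Then
\begin{equation}\label{3.2}
\E\exp(w\cdot(u-m))\leq\exp(2|w|^2/t),\qquad \E\varrho_w(Y)^4\leq\exp(6|w|^2/t).
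\end{equation}
The first inequality follows from $t(u-m)=\E[W_t|Y]-W_t$. The second is an equality when $u$ is constant, and follows in general by convexity.

A probability law on $\R^2\times\C^2$ is called \emph{split} if it is the law of a sum $c+\sum_{i\geq1}Z_i$, convergent in $L^2$, with the following properties. The term $c$ is constant, the $Z_i=(p^i,q^i)$ are independent with mean $0$, and for each $i$,
\begin{equation}\label{3.3}
\mbox{$Z_i$ is Gaussian,\quad or $p^i=0$,\quad or $q^i=\lambda_ip^i$ with a constant $\lambda_i\in\C$.}
\end{equation}
Split laws are preserved by translations, and by the maps $(p,q)\mapsto(sp,q+\lambda p)$ with $s>0$, $\lambda\in\C$.

Suppose that for each $n$ in an infinite sequence we are given $u$ as above, a probability space $(\Omega,\nu)$, and functions $\theta:\Omega\to\R^n$, $\zeta:\Omega\to\C^n$ with $|\theta|,|\zeta|\leq1$. Write $\theta(\ba)=\theta\cdot\ba$ and $\zeta(\ba)=\zeta\cdot\ba$, and use the notation \eqref{2.4}. Assume that, uniformly for unit vectors $\ba,\bb\in\R^n$,
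\begin{equation}\label{3.4}
\E_\nu\big(\theta(\ba)^2+|\zeta(\ba)|^2\big)\ll1/n,\qquad \E_\nu|J(\ba,\bb)|^2=o(1/n).
\end{equation}
For $z\in\Omega$ define the linear map
\[
Z_z(\bx,\by)=(\theta(\bx),\theta(\by);\zeta(\bx),\zeta(\by))\in\R^2\times\C^2 .
\]
Let $\pi_z$ be the conditional law of $Z_z(u-m)$ given $Y$. This is a random probability measure.

\begin{lemma}
Assume \eqref{3.4}, and fix $t_0,\beta>0$. For each $n$ there are $t\in[t_0,2t_0]$ and $\Omega'\subset\Omega$ with $\nu(\Omega')\geq1-\beta$ such that the following holds. If a point $z\in\Omega'$ is chosen for each $n$, and $\pi_z$ converges in law along a subsequence, then the limit is almost surely split.
\end{lemma}

\begin{proof}
Matrices are given the Hilbert--Schmidt inner product and norm, unless we speak of the operator norm.

\emph{Choice of $t$.} Put $R=(1+\Sigma)^{-1/2}$, and consider the quadratic form
\[
Q(w)=\E\big(\|R\,\partial_w\Sigma\,R\|^2+|\Sigma w|^2\big).
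\]
By \eqref{3.1} and It\^o's formula,
\[
-\frac d{dt}\,\E\big(2\log\det(1+\Sigma)+\tr\Sigma\big)\geq\tr Q .
\]
The expectation on the left is non-negative, and it is $\ll n$ at time $t_0$ by \eqref{3.2}. So we can fix $t\in[t_0,2t_0]$ with $\tr Q\ll n$. For $\lambda=1,2,\ldots$ put $T_\lambda=\lambda\Sigma(\lambda+\Sigma)^{-1}$. Then
\begin{equation}\label{3.5}
0\leq T_\lambda\leq\lambda,\qquad 0\leq\Sigma-T_\lambda\leq\Sigma^2/\lambda,\qquad
\|\partial_wT_\lambda\|\leq\lambda\|R\,\partial_w\Sigma\,R\| .
\end{equation}

\emph{Choice of $\Omega'$.} For $a=1,2$, let $\alpha_0^a,\alpha_1^a,\alpha_2^a$ be the vectors $\theta$, ${\rm Re}\,\zeta$, ${\rm Im}\,\zeta$, placed in the $a$-th summand of $\R^n\oplus\R^n$. Let $B$ be any of the matrices $\alpha_0^a(\alpha_j^b)^T-\alpha_j^a(\alpha_0^b)^T$. By \eqref{3.4}, for independent $z,z'$ we have $\E\langle B(z),B(z')\rangle^2=o(1/n)$. That is, the operator $\E_\nu B\otimes B$ has Hilbert--Schmidt norm $o(n^{-1/2})$. Hence
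\begin{equation}\label{3.6}
\E_\nu\|\pr_{\mathcal S}B\|^2=o(1),
\end{equation}
uniformly for linear spaces $\mathcal S$ of matrices with $\dim\mathcal S\leq2n$. Here $\pr$ denotes orthogonal projection.

A \emph{word} is a product $\Pi=T_{\lambda_1}(Y^1)\cdots T_{\lambda_l}(Y^l)$ with $l\geq0$, where the $Y^i$ are independent copies of $Y$. There are countably many words. Let $P_j$ be the projection on the eigenspaces of $Q$ with eigenvalue $>4^j$. It has rank $\ll4^{-j}n$. So \eqref{3.4} gives $\E_\nu\E|P_j\Pi\alpha|^2\ll_\Pi4^{-j}$ for each of our six vectors $\alpha$. We apply Markov's inequality to suitably weighted sums of these quantities, and of those in \eqref{3.6}. This gives sets $\Omega'$ of measure $\geq1-\beta$ such that every sequence of points $z\in\Omega'$ has the following two properties.
\begin{itemize}
\item[(A)] For every word $\Pi$ and every $\alpha$, we have $\E|P_j\Pi\alpha|^2\ll_\Pi2^{-j}$.
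\item[(B)] Let $\Pi,\Pi'$ be words, independent of each other and of $Y$, and let $\mathcal S$ be the random space $\{\Pi\,\partial_wT_\lambda(Y)\,\Pi':w\in\R^{2n}\}$. Then $\E\|\pr_{\mathcal S}B\|^2\to0$.
\end{itemize}
We fix such a sequence of points.

\emph{An algebra of operators.} Fix a free ultrafilter containing the given subsequence, and take all limits along it. Bounded sequences of vectors define elements of the Hilbert space ultraproduct of the spaces $\R^{2n}$, and sequences of matrices of bounded operator norm act on it. Let $\cA$ be the algebra with $1$ generated by the symmetric operators $\E[h(Y)T_\lambda(Y)]$, where $\lambda$ is fixed and $h$ is any sequence of real functions which is bounded in $L^2$. Let $\cH$ be the smallest closed $\cA$-invariant subspace containing the six vectors $\alpha$.

Call a bounded sequence $w$ \emph{tame} if $Q(w)$ is bounded. A product of generators of $\cA$ has the shape $\E[h_1(Y^1)\cdots h_l(Y^l)\Pi]$. So by (A) and the Cauchy--Schwarz inequality, every element of $\cH$ is a limit of tame vectors. By \eqref{3.2}, $\langle\Sigma w,w\rangle$ has norm $\ll|w|^2$ in each $L^p$. With \eqref{3.5}, this gives
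\begin{equation}\label{3.7}
\lim_{\lambda\to\infty}\lim_n\E\langle(\Sigma-T_\lambda)w,w'\rangle^2=0\quad\mbox{for $w,w'\in\cH$.}
\end{equation}

For tame $w$ and uniformly bounded $h$, consider
\[
D=\E\big[h(Y)\big(T_\lambda(Y+w)-T_\lambda(Y)\big)\big]
=\int_0^1\E\big[h(Y-sw)\varrho_{sw}(Y)\,\partial_wT_\lambda(Y)\big]\,ds .
\]
This operator lies in $\cA$, since it arises from the function $h(Y-w)\varrho_w(Y)-h(Y)$. By \eqref{3.2} and \eqref{3.5} its Hilbert--Schmidt norm is bounded, so it is compact on $\cH$. Let $\cI$ be the two-sided ideal of $\cA$ generated by all such $D$. We have
\[
|\langle B,\Pi\,\partial_wT_\lambda\,\Pi'\rangle|\ll\|\pr_{\mathcal S}B\|\,\|\partial_wT_\lambda\| .
\]
The first factor on the right is bounded and tends to $0$ in probability by (B). The second is bounded in $L^2$, and is independent of $\Pi,\Pi'$. Multiplying by the functions $h_i$ and by $\varrho_{sw}$, and applying H\"older's inequality, we find $\lim\langle B,X\rangle=0$ for $X\in\cI$. That is,
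\begin{equation}\label{3.8}
\langle\alpha_0^a,X\alpha_j^b\rangle=\langle\alpha_j^a,X\alpha_0^b\rangle\quad\mbox{for $X\in\cI$ and all $a,b,j$.}
\end{equation}

As $\cI$ acts on $\cH$ as a self-adjoint algebra of compact operators, $\cH$ is the orthogonal sum of the common kernel $\cH_0$ of $\cI$ and of subspaces $\cK$ on which $\cI$ acts irreducibly and non-trivially (\cite[\S1.4]{Ar}; the proof is the same over $\R$). All these summands are $\cA$-invariant, because $\cI$ is an ideal. Only countably many of them receive a non-zero projection of some $\alpha$.

\emph{Independence.} Put $\psi(w)=\log\int\exp(w\cdot(u-m))\,d\mu_Y(u)$. The Hessian of $\psi$ at $w$ is $\Sigma(Y+w)$. Let $w$ lie in a closed $\cA$-invariant subspace of $\cH$, and $w'$ in its orthogonal complement in $\cH$. Taking $h=\langle T_\lambda w,w'\rangle$ gives $\E h^2\to0$. By \eqref{3.7}, also $\langle\Sigma w,w'\rangle\to0$ in $L^2$. By \eqref{3.2}, $\langle\Sigma(Y+w'')w,w'\rangle\to0$ in $L^1$, uniformly for bounded $w''$. Integrating twice, we obtain
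\begin{equation}\label{3.9}
\psi(w+w')-\psi(w)-\psi(w')\to0\quad\mbox{in $L^1$.}
\end{equation}

Next let $w\in\cH_0$, and let $w'$ be tame. Take $h=\langle(T_\lambda(Y+w')-T_\lambda(Y))w,w\rangle$ in the definition of $D$, with $w'$ as the shift. Since $Dw=0$, we get $\E h^2\to0$. As before, $\langle(\Sigma(Y+w')-\Sigma(Y))w,w\rangle\to0$ in $L^1$. The derivative of $\Sigma$ is the third central moment of $\mu_Y$. So by \eqref{3.2} this expression is equicontinuous in $w'$, and the conclusion extends to all $w'\in\cH$. Hence
\begin{equation}\label{3.10}
\psi(w)-\tfrac12\langle\Sigma w,w\rangle\to0\quad\mbox{in $L^1$, for $w\in\cH_0$.}
\end{equation}

Choose a countable $\Q$-subspace of $\cH$ containing the six vectors, their projections to the summands, and the vectors $\iota w$ used below. Consider the joint conditional law, given $Y$, of the variables $w\cdot(u-m)$ with $w$ in this subspace. By \eqref{3.2}, it converges in law, together with its Laplace transform, to the random law of centred variables $\xi(w)$. By \eqref{3.9} and \eqref{3.10}, almost every realization of this law has the following properties. The variables attached to mutually orthogonal invariant subspaces are independent, and those attached to $\cH_0$ are jointly Gaussian. Moreover, since $\E\,\xi(w)^2\ll|w|^2$, each $\xi(\alpha)$ is the $L^2$-sum of the variables attached to the projections of $\alpha$. It remains to verify \eqref{3.3} for each summand $\cK$.

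\emph{The summands.} Suppose first that $\cK$ is equivalent to another summand, through an isometry $\iota$ commuting with $\cI$, and hence with $\cA$. The graphs of $\iota$ and $-\iota$ are invariant and orthogonal. So for $w\in\cK$, the variables $\xi(w)$ and $\xi(\iota w)$ are independent, and so are their sum and their difference. By the Kac--Bernstein theorem, $\xi(w)$ is Gaussian. Thus $\cK$ contributes a Gaussian term.

Otherwise, by Schur's lemma, the projection on $\cK$ lies in the bicommutant of $\cI$. By the bicommutant theorem, \eqref{3.8} then remains true for the projections $v_j^a$ of the $\alpha_j^a$ to $\cK$, and for $X$ in the norm closure $\ov\cI$. If $v_0^1=v_0^2=0$, we are in the second case of \eqref{3.3}. If not, the space $\mathcal D=\ov\cI v_0^1+\ov\cI v_0^2$ is dense in $\cK$. For $j=1,2$, relation \eqref{3.8} shows that
\[
\Theta_j(X_1v_0^1+X_2v_0^2)=X_1v_j^1+X_2v_j^2
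\]
defines a symmetric operator on $\mathcal D$ which commutes with $\ov\cI$. Now $\ov\cI$ contains a projection $P$ whose rank on $\cK$ is finite and positive. The space $P\cK=P\mathcal D$ lies in $\mathcal D$ and is stable under $\Theta_j$. So $\Theta_j$ has an eigenvector $w$, with a real eigenvalue $\lambda_j$. As $\ov\cI w$ is dense in $\cK$ and $\Theta_j$ is symmetric, we get $\Theta_j=\lambda_j$. Hence $v_j^a=\lambda_jv_0^a$, and we are in the third case of \eqref{3.3}.
\end{proof}

For $Z=(p,q)\in\R^2\times\C^2$ put $J(Z)=p_1q_2-p_2q_1$. Let $\cM$ be the set of $Z$ with $q_1\neq q_2$ and
\begin{equation}\label{3.11}
e^{2p_1}|q_1-q_2|^2=|q_2|^2,\qquad e^{2p_2}|q_1-q_2|^2=|q_1|^2 .
\end{equation}
On $\cM$ put $x(Z)=q_2/(q_2-q_1)$. Then $p=(\log|x|,\log|1-x|)$, so $p$ determines $x(Z)$ up to complex conjugation.

\begin{lemma}
Let $Z$ have a split law, and let $Z'$ be an independent copy.

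{\rm (i)} If $J(Z)=0$ almost surely, then $J(Z-Z')=0$ almost surely.

{\rm (ii)} There is a countable set which contains $x(Z)$ almost surely on the event $Z\in\cM$.
\end{lemma}

\begin{proof}
(i) The law of $Z$ is unchanged if some $Z_i$ are replaced by $Z_i'$. Taking second differences, we see that the differences $Z_i-Z_i'$ are pairwise orthogonal for the quadratic form $J$. Further, $J(Z_i-Z_i')=0$. This is clear in the last two cases of \eqref{3.3}. In the Gaussian case, $J$ vanishes on a translate of the linear space supporting $Z_i$, and hence on that space.

(ii) We may assume $\Pr(Z\in\cM)>0$. Write each Gaussian $Z_i$ with $p^i\neq0$ as a sum of infinitely many independent Gaussian terms with the same property, and renumber. Put $Z_{>l}=\sum_{i>l}Z_i$.

Call a set \emph{closed} if it is the zero set of a family of polynomials in $e^{2p_1}$, $e^{2p_2}$, ${\rm Re}\,q$, ${\rm Im}\,q$. This is a Noetherian topology, invariant under translations. Among the closed sets $\cN$ on which \eqref{3.11} holds, choose a minimal one such that
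\[
\beta:=\Pr(s_0+Z_{>l_0}\in\cN\cap\cM)>0\quad\mbox{for some $s_0$ and $l_0$.}
\]
Let $G_l$ be the set of $s$ with $\Pr(s+Z_{>l}\in\cN\cap\cM)>\frac12$. By L\'evy's zero--one law, for large $l$ the point $s_0+Z_{l_0+1}+\cdots+Z_l$ lies in $G_l$ with probability $\geq\beta/2$.

For $s,s'\in G_l$, the point $s+Z_{>l}$ lies in $\cN\cap(\cN+s-s')\cap\cM$ with positive probability. By minimality and symmetry, $\cN$ is invariant under translation by $s-s'$. So \eqref{3.11} holds along an arithmetic progression with difference $s-s'$ through a point of $\cM$. A non-constant exponential is not a rational function, so $s-s'$ has $p$-component $0$.

Thus $p^{l_0+1}+\cdots+p^l$ has an atom of mass $\geq\beta/2$ for all large $l$. Apply the Kolmogorov--Rogozin inequality to each coordinate. It gives constants $c_i$ with $\sum_i\Pr(p^i\neq c_i)<\infty$. So almost surely $p^i=c_i$ for all but finitely many $i$. In particular, there is no Gaussian term with $p^i\neq0$.

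It now suffices to show that on the event $Z\in\cM$, each $p^i$ is almost surely an atom of its own law. We may assume $q^i=\lambda_ip^i$. Given the other terms, $Z$ lies in a real plane $q=\lambda_ip+q^0$. So it is enough to show that such a plane meets $\cM$ in a countable set. If not, the intersection contains a real analytic arc. On this arc $p$ is not constant, and $e^{2p_1},e^{2p_2}\in\R(p_1,p_2)$ by \eqref{3.11}. Let $l\geq1$ be the dimension of the $\Q$-span of $p_1,p_2$ modulo constants. Then $\C(p_1,p_2,e^{2p_1},e^{2p_2})$ has transcendence degree $\leq l$ over $\C$. But by Ax's theorem \cite{Ax}, this degree is at least $l+1$.
\end{proof}

\section{Large sets of solutions}

Let $d\geq1$, and let $U$ be a finite subset of $F(C)$ with
\begin{equation}\label{4.1}
d\leq\deg x\leq2d\quad\mbox{for $x\in U$.}
\end{equation}
Let $V\subset F(C)^*\otimes\R$ be a space of dimension $n$, spanned by images of functions, which contains $\btwo$ and contains $\bx,\by$ for every $x\in U$. We identify $x\in U$ with $u=(\bx,\by)\in V^2$; by Lemma 1, different $x$ give different $u$. We give $U$ the pseudo-metric
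\[
\dist(x,x')=d^{1/2}\rho(\bx,\bx')\asymp\big(M(x,x')/d\big)^{1/2}.
\]

\begin{proposition}
For every $\eps\in(0,1)$ there is $n_0$, depending only on $\eps$, such that for $n\geq n_0$ every $U'\subset U$ with $|U'|\geq e^{\eps n}$ has the following properties.

{\rm (i)} $\diam U'>1/\eps$.

{\rm (ii)} $U'$ has a subset with at least $e^{-\eps n}|U'|$ elements and diameter at most $\eps\diam U'$.
\end{proposition}

\begin{proof}
Suppose that, for a fixed $\eps$, there is a sequence of counterexamples with $n\to\infty$. Put $\Delta=\diam U'$ and $\Lambda=(1+\Delta^2)d$. We may assume that either $\Delta\to\infty$ or $\Delta$ is bounded. Implied constants may depend on the sequence, but not on $n$.

\emph{Choice of a norm.} Take $x_1,x_2\in U'$ at distance $\Delta$, and define $N_0$ on $V^*$ by $N_0(\ell)^2=\ell(\btwo)^2+\ell(\bx_1)^2+\ell(\bx_2)^2$. By monotonicity and \eqref{2.2},
\begin{equation}\label{4.2}
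[N_0,N_0]\asymp\Lambda,\qquad [\bx^+,N_0]+[\by^+,N_0]\ll\Lambda\quad(x\in U').
\end{equation}
The seminorm $\ba\mapsto[\ba^+,N_0]$ is a norm on $V$. For if it vanishes at $\ba$, then $\deg\ba=0$, so $\ba\in F^*\otimes\R$. Further, $\ba$ has height $0$, so $\ba=0$ by Dirichlet's unit theorem.

For a positive definite quadratic form $A$ on $V^*$, put $N_A=(A+N_0^2)^{1/2}$. By what we have just seen, $[N_A,N_A]$ grows at least like the square root of the largest eigenvalue of $A$. So the function
\[
[N_A,N_A]-(\Lambda/n)\log\det A
\]
attains its minimum. Let $A$ be a minimum point, and put $N=N_A$. Since $N_{A/100}\leq N/10+N_0$ and $N_0\leq N$, comparison with $A/100$ gives
\[
[N,N]\leq[N_0,N_0]+\tfrac{21}{100}[N,N]+\Lambda\log100 .
\]
Hence $[N,N]\asymp\Lambda$. Define $\nu,\theta,\zeta$ by means of $N$. By \eqref{2.1} with $h=N_0$, and by \eqref{4.2} and Lemma 2,
\begin{equation}\label{4.3}
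\E_\nu\big(|\theta(\bx)|+|\theta(\by)|\big)\ll1\quad(x\in U').
\end{equation}

Use $A$ to identify $V^*$ and $V$ with the Euclidean space $\R^n$. Then $|\theta|,|\zeta|\leq1$. The derivative of $[N_A,N_A]$ in the direction of a quadratic form $A_1$ is $2[A_1/2N,N]=[N,N]\,\E_\nu A_1(\theta)$. So minimality gives
\begin{equation}\label{4.4}
\E_\nu\theta(\ba)^2=\frac{\Lambda}{[N,N]}\cdot\frac{|\ba|^2}{n}\quad(\ba\in V).
\end{equation}
By \eqref{2.5}, $\E_\nu|\zeta(\ba)|^2$ has the same value. Lemma 3 now shows that \eqref{3.4} holds.

\emph{Choice of $t$.} Let $u$ be uniformly distributed on $U'$, and use the notation of Section 3. The point $z$ is drawn from $\nu$, independently of everything else. Let $\xi$ be either of the two real coordinates of $Z_z(u-m)$. By \eqref{4.3} and \eqref{3.2},
\[
\E\xi^2\leq(\E|\xi|)^{1/2}(\E|\xi|^3)^{1/2}\ll t^{-3/4}.
\]
By \eqref{4.4} this means $\E|u-m|^2\ll nt^{-3/4}$. So by \eqref{3.1} we can fix $t_0>0$, independent of $n$, such that
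\begin{equation}\label{4.5}
I(u;Y_t)\leq\eps n/8\quad\mbox{for $t\leq2t_0$.}
\end{equation}
Take $t$ as in Lemma 5; it does not depend on $\beta$. Given $Y$, let $u'$ be drawn from $\mu_Y$ independently of $u$. By \eqref{3.2}, all moments of $Z_z(u-u')$ are bounded.

\emph{First case: $\Delta\to\infty$.} By \eqref{4.3} and \eqref{2.7}, the variables $Z_z(u)$ are tight. By Lemma 1, $M(x,y)/\Lambda\to0$. So \eqref{2.8} shows that $J(Z_z(u))\to0$ in probability. We claim that also
\begin{equation}\label{4.6}
J(Z_z(u-u'))\to0\quad\mbox{in probability.}
\end{equation}
Otherwise, along a subsequence, there are $c>0$ and a set of $z$ of measure $\geq c$ on which $\Pr(|J(Z_z(u-u'))|>c\mid z)\geq c$. By Markov's inequality, applied to \eqref{4.3}, \eqref{2.7} and \eqref{2.8}, we can choose $z$ in this set and in $\Omega'$ so that, for this sequence of points, $Z_z(u)$ is tight and $J(Z_z(u))\to0$ in probability. Along a further subsequence, the conditional laws of $Z_z(u)$ given $Y$ converge in law. The limit is almost surely split by Lemma 5, and it is carried by $J=0$. This contradicts Lemma 6(i), and so \eqref{4.6} holds.

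As the moments are bounded, \eqref{4.6} holds also in $L^2$. Apply the second inequality of \eqref{2.8} to $u-u'$, and let first $n\to\infty$ and then $\tau\to0$. This gives $\E M(\bx-\bx',\by-\by')=o(\Lambda)$. By Lemma 1, $\E M(x,x')=o(\Lambda)$. So for large $n$, the event $\dist(x,x')\leq\eps\Delta/2$ has probability $\geq\frac12$.

Let $P$ be the probability of the same event for two independent uniform elements of $U'$. By \eqref{4.5} and the data processing inequality,
\[
\tfrac12\log(1/P)-\log2\leq I(u;u')\leq\eps n/8 .
\]
Hence $P\geq e^{-\eps n}$ for large $n$. So some ball of radius $\eps\Delta/2$ contains at least $e^{-\eps n}|U'|$ elements of $U'$. Thus (ii) holds. Since (i) holds as well, we have a contradiction.

\emph{Second case: $\Delta$ is bounded.} Now $\Lambda\asymp d$. Let $\mathbb D=\{w\in\C:|w-2i|\leq1\}$. For $x\in U'$, define a measure $\sigma_x$ on the Riemann surfaces $\Omega_v$ by
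\[
d\sigma_x=d^{-1}\,{\bf1}_{x(z)\in\mathbb D}\,|\nabla\ell(\bx)|^2\,d\omega .
\]
Its total mass is $\asymp1$. Pull back $\mathcal O(1)$ by $x$, with the Fubini--Study metric at the infinite places and the usual metric at the finite ones. This gives a nef divisor which is at most $\ov D_{\bx^++\btwo^+}$, and whose curvature measure is $\gg d\cdot\sigma_x$. So $\int f(\ell)\,d\sigma_x\ll[f,\bx^++\btwo^+]/d$ for every convex $f\geq0$, in any space $V$ containing $\bx$ and $\btwo$. We apply this to $N$, and to the absolute value of the linear function attached to $x-x'$. Using \eqref{4.3} and \eqref{2.2}, we obtain
\begin{equation}\label{4.7}
\int\big(\|\ell\|+\big|\log|x-x'|\big|\big)\,d\sigma_x\ll1\quad\mbox{for distinct $x,x'\in U'$.}
\end{equation}
Fix a constant $H$ so large that the integrand is $\leq H$ on at least half of the mass of $\sigma_x$.

Let $\Omega_H$ be the set of $z$ at infinite places with $\|\ell\|\leq H$. There $\ell(\btwo)=\log2$ and $\nabla\ell(\btwo)=0$. Hence on $\Omega_H$ we have $\|\ell\|\asymp1$ and
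\[
\nabla\ell=\|\nabla\ell^\perp\|\,\tilde\zeta,\qquad\mbox{where }\ \tilde\zeta=\zeta+\lambda\theta,\quad \lambda=-\zeta(\btwo)/\theta(\btwo)\ll1 .
\]
In particular, $d\sigma_x\asymp{\bf1}_{x\in\mathbb D}|\tilde\zeta(\bx)|^2d\nu$ on $\Omega_H$. Put $\tilde Z_z(u)=(\ell(\bx),\ell(\by);\tilde\zeta(\bx),\tilde\zeta(\by))$. Differentiating $x+y=1$ gives $x\tilde\zeta(\bx)+y\tilde\zeta(\by)=0$. So if $\tilde\zeta(\bx)\neq0$, then $\tilde Z_z(u)\in\cM$ and $x(\tilde Z_z(u))=x(z)$. The same relation for $x'$ yields
\[
(x'-x)\,\tilde\zeta(\bx)/y=x'\,\tilde\zeta(\bx-\bx')+y'\,\tilde\zeta(\by-\by').
\]
Consequently, for $x\neq x'$ we have
\begin{equation}\label{4.8}
|\tilde\zeta(\bx)|\ll|Z_z(u-u')|
\end{equation}
on a subset of $\Omega_H$ of $\sigma_x$-measure $\gg1$.

Call $u$ \emph{light} if $\mu_Y(u)\leq e^{-\eps n/2}$. The variable $\log(|U'|\mu_Y(u))$ has mean $I(u;Y)$, and its negative part has mean $\leq1$. It exceeds $\eps n/2$ when $u$ is not light. So by \eqref{4.5}, $u$ is light with probability $\geq\frac23$ for large $n$. The probability that $u$ is light and equal to $u'$ tends to $0$.

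Consider the event that $u$ is light, $z\in\Omega_H$, $x(z)\in\mathbb D$, and \eqref{4.8} holds. The integral of $|\tilde\zeta(\bx)|^2$ over this event is $\gg1$, and that of $|\tilde\zeta(\bx)|^4$ is $\ll1$. Also, $\tilde Z_z(u-m)$ has bounded moments on $\Omega_H$. It follows that for suitable constants $H_1,H_2$, the event
\[
\cE:\quad u\mbox{ is light},\quad z\in\Omega_H,\quad x(z)\in\mathbb D,\quad
H_1^{-1}\leq|\tilde\zeta(\bx)|\leq H_1,\quad|\tilde Z_z(m)|\leq H_2
\]
has probability $\gg1$. On $\cE$, the point $\tilde Z_z(u)$ lies in a fixed compact subset of $\cM$, and $d\nu\ll d\sigma_x$. By \eqref{4.7} and Markov's inequality, we can therefore choose $z\in\Omega'$ with
\begin{equation}\label{4.9}
\Pr(\cE\mid z)\gg1,\qquad
\E\Big[{\bf1}_{\cE}{\bf1}_{u\neq u'}\big|\log|x(z)-x'(z)|\big|\;\Big|\;z\Big]\ll1 .
\end{equation}

Fix these points $z$. Let $\pi'$ be the conditional law of $\tilde Z_z(u)$ given $Y$, restricted to the event $\cE$. Pass to a subsequence along which $\|\ell\|$ and $\lambda$ converge, and along which $\pi_z$, $\pi'$ and $\tilde Z_z(m){\bf1}_{|\tilde Z_z(m)|\leq H_2}$ converge jointly in law. By Lemma 5, the limit of $\pi'$ is almost surely dominated by a split law. It is carried by $\cM$, so by Lemma 6(ii) its image under $Z\mapsto x(Z)$ is purely atomic. By the first part of \eqref{4.9}, it is non-zero with positive probability.

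On the other hand, the second part of \eqref{4.9} gives, for $0<\tau<\frac12$,
\[
\E\,(\pi'\times\pi')\big\{|x(Z)-x(Z')|<\tau\big\}\ll1/|\log\tau|+e^{-\eps n/2}.
\]
So the image of the limit of $\pi'$ almost surely has no atoms. This contradiction completes the proof of the Proposition.
\end{proof}

\section{Proof of the Theorem for curves over $\Qb$}

We keep the notation of Section 4. Let $0<\eta<\frac12$. An \emph{$\eta$-chain} of length $l$ consists of an element $x_0\in U$, non-empty subsets $U_1\kdots U_l$ of $U$, and numbers $R_1\kdots R_l$, such that
\[
R_{j+1}\leq\eta R_j,\quad R_l\geq1/\eta,\quad \diam U_j\leq\eta R_j,\quad
R_j/2\leq\dist(x_0,x)\leq4R_j\ \ (x\in U_j).
\]

\begin{lemma}
There are absolute constants $\eta,c>0$ such that every $\eta$-chain satisfies
\[
\prod_{j=1}^l\max(2,c|U_j|)\leq(l/c)^{2n}.
\]
\end{lemma}

\begin{proof}
Choose $x_j\in U_j$. Let $\cW_j$ be the set of vectors $\pm\bx$, $\pm\by$, $\bx-\bx'$, $\by-\by'$ with $x,x'\in U_j$. Put $\cW_{>j}=\sum_{i>j}\cW_i$. By \eqref{2.2} and the definition of a chain,
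\begin{equation}\label{5.1}
\deg\ba\leq4d,\quad M(\ba,\bx_j)\ll\eta^2R_j^2d\quad(\ba\in\cW_j),\qquad
M(\bb,\bx_0)\ll\eta^2R_j^2d\quad(\bb\in\cW_{>j}).
\end{equation}
Call $\ba\in\cW_j$ \emph{bad} if $\deg(\ba-\bb)\leq\eta_0d$ for some $\bb\in\cW_{>j}$. Here $\eta_0\leq1/200$ is an absolute constant which is chosen below.

We claim that, in the seminorm $\deg$, all bad elements of $\cW_j$ lie within $d/100$ of one line $L$ through $0$. If not, there are bad elements $\ba_1,\ba_2$ such that $\deg\ba_1>d/100$ and $\ba_2$ is at distance $>d/100$ from $\R\ba_1$. They satisfy the first condition of Lemma 4 with an absolute constant $B$. We take $\eta_0$ to be admissible for this $B$. The corresponding vectors $\bb_1,\bb_2$ have degree $\asymp d$. By \eqref{5.1}, both $\rho(\ba_i,\bx_j)$ and $\rho(\bb_i,\bx_0)$ are $\ll\eta R_jd^{-1/2}$. If $\eta$ is small, the triangle inequality gives
\[
M(\ba_1,\ba_2)+M(\bb_1,\bb_2)\ll\eta^2R_j^2d,\qquad M(\ba_1,\bb_1)\gg R_j^2d .
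\]
For small enough $\eta$ this contradicts Lemma 4, which proves the claim.

We have $\deg(s\bx_j+t\by_j)\geq d\max(|s|,|t|)$ for real $s,t$. So $\bx_j$ and $\by_j$ are not both bad. Next, give $V^2$ the seminorm $\deg\bx+\deg\by$. By Lemma 1, distinct elements of $U$ are at least $d/2$ apart in this seminorm. Fix $u\in U_j$. The differences $u'-u$, with $u'\in U_j$, of which both coordinates are bad lie in a ball of radius $8d$, and within $d/50$ of the plane $L^2$. So their number is bounded by an absolute constant.

Consequently there is a set $A_j\subset V^2$ with $|A_j|\geq\max(2,c|U_j|)$ such that each difference of two distinct elements of $A_j$ has a coordinate which is not bad. Indeed, we can take either $\{0,(\bx_j,\by_j)\}$ or a suitable subset of $U_j$.

Consider the sums $w_1+\cdots+w_l$ with $w_j\in A_j$. Given two different choices of $(w_1\kdots w_l)$, look at the first index where they differ. The definition of badness shows that the two sums are more than $\eta_0d$ apart. All these sums lie in a ball of radius $4ld$ in a space of dimension $2n$. Comparing volumes, we get $\prod_j|A_j|\leq(1+8l/\eta_0)^{2n}$. After decreasing $c$, this proves the lemma.
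\end{proof}

We now show that for every $\gamma>0$,
\begin{equation}\label{5.2}
|U|<e^{\gamma n}\quad\mbox{if $n$ is large in terms of $\gamma$.}
\end{equation}
First apply Lemma 7 to chains of singletons. It shows that for large $n$ and any $x_0\in U$, the values $\dist(x_0,x)\geq2/\eta$ meet at most $n^2$ of the intervals $[2^i,2^{i+1})$.

Choose $l$ with $l\gamma/2>2\log(l/c)$, and put $\eps=\min(\eta/12,\gamma/6l)$. Let $n$ be large, and let $U'\subset U$ satisfy $|U'|\geq e^{3\eps n}$. Let $\tau$ be the least radius of a closed ball in $U'$ with at least $e^{-2\eps n}|U'|$ elements. Let $A$ be such a ball, with centre $x^*$. By part (i) of the Proposition, $2\tau>1/\eps$.

The ball of radius $\tau/3\eps$ about $x^*$ has fewer than $e^{-\eps n}|U'|$ elements. For otherwise, by part (ii), it would have a subset with at least $e^{-2\eps n}|U'|$ elements and diameter $\leq2\tau/3$, against the choice of $\tau$. Hence there is $R\geq\tau/6\eps$ such that at least $|U'|/2n^2$ elements of $U'$ have distance in $[R,2R)$ from $x^*$. By part (ii), these elements include a set $A'$ with
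\[
|A'|\geq e^{-2\eps n}|U'|,\qquad \diam A'\leq4\eps R .
\]
Moreover, $\diam A\leq12\eps R$, and every point of $A$ has distance between $R/2$ and $4R$ from every point of $A'$.

Suppose that $|U|\geq e^{\gamma n}$. Apply this construction to $U'=U$, and put $U_1=A'$, $R_1=R$. Repeat it with $A$ in place of $U'$, and continue for $l$ steps in all. Take $x_0$ in the last set $A$. We obtain an $\eta$-chain with $|U_j|\geq e^{\gamma n/2}$ for all $j$. By Lemma 7, $(ce^{\gamma n/2})^l\leq(l/c)^{2n}$, which is false for large $n$. This proves \eqref{5.2}.

It remains to remove the restrictions imposed in Section 4. Let $U$ be any finite set of non-constant functions in $\Qb(C)$. Let $G$ be the group generated by $\Qb^*$ and the functions $x,1-x$ with $x\in U$, and suppose that $G/\Qb^*$ has rank $\leq r$. We show that
\begin{equation}\label{5.3}
|U|\leq e^{o(r)}\quad\mbox{as $r\to\infty$, uniformly in $C$ and $U$.}
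\end{equation}

The degree is a norm on $V_0=(G/\Qb^*)\otimes\R$. Let $w_P$ be the dual norm of $\ord_P$. Using an Auerbach basis of $V_0$, we see that $\sum_Pw_P\leq2r$. Among the forms $\lambda_P=\ord_P/w_P$ with $w_P\neq0$, choose a basis $(\lambda_{P_i})$ of $V_0^*$ whose determinant has maximal absolute value. Every $\lambda_P$ is a combination of the $\lambda_{P_i}$ with coefficients in $[-1,1]$. Hence
\begin{equation}\label{5.4}
\max_i|\lambda_{P_i}(\ba)|\leq\deg\ba\leq r^2\max_i|\lambda_{P_i}(\ba)|\quad(\ba\in V_0).
\end{equation}
The differentials $dg/g$ with $g\in G$ span a space of dimension $\leq r$ over $\Qb$. So the non-zero ones have at most $r$ different orders at a given point $P$. If $\ord_Px=j>0$, then $dg/g$ has order $j-1$ for $g=y$. If $\ord_Px=-j<0$, the same holds for $g=y/x$. Therefore $\ord_Px$ takes at most $2r+1$ values on $U$. By \eqref{5.4}, the degrees of the elements of $U$ lie in $O(r^3)$ intervals $[d,2d]$.

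Further, by \eqref{5.4}, each of the functions $x$, $y$, $x/y$ has a zero or a pole at some $P_i$. So each $x\in U$ takes at least two of the values $0,1,\infty$ at these points. The six M\"obius transformations permuting $0,1,\infty$ change neither the degrees nor the group $G$. Hence, at the cost of a factor $O(r^5)$ in $|U|$, we may assume that \eqref{4.1} holds, and that there are points $P,Q$ with $x(P)=0$ and $x(Q)=1$ for all $x\in U$.

The group generated by the functions $x$ then contains no constant other than $1$, and so it has rank $\leq r$. The same holds for the functions $y$. Thus $\btwo$ and all $\bx,\by$ lie in a space $V$ of dimension $n=2r+1$; if necessary, we adjoin constants to reach this dimension. Now \eqref{5.3} follows from \eqref{5.2}. \qed

\section{Proof of the Theorem in the general case}

Take finitely many non-constant solutions of \eqref{1.2}, and let $U\subset K\setminus k$ be the set of their values $a_1x_1$. Different solutions give different values. Let $G$ be the group generated by the elements $x,1-x$ with $x\in U$, and let $g_1\kdots g_t$ generate $G\cap k^*$. By \eqref{1.1}, the group $G/(G\cap k^*)$ has rank $\leq2r+2$.

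The field $\Qb(U)$ is the function field of a smooth variety $X$ over $\Qb$. We shrink $X$ so that the functions $x$, $1-x$, and $x-x'$ for distinct $x,x'\in U$, are regular and nowhere zero. As $k$ is algebraically closed, each $x\in U$ is transcendental over $\Qb(g_1\kdots g_t)$. So $dx$ is not in the span of $dg_1\kdots dg_t$.

Take a general point $P\in X(\Qb)$. The fibre of $(g_1\kdots g_t)$ through $P$ is smooth at $P$, and none of the differentials $dx$ vanishes on its tangent space. Choose a tangent vector on which they are all non-zero, and an irreducible curve in the fibre which is smooth at $P$ and has this tangent. Let $C$ be the smooth projective model of this curve.

The elements of $U$ restrict to distinct non-constant functions on $C$, while the $g_i$ restrict to constants. So the restrictions of the functions $x,1-x$ generate a group of rank $\leq2r+2$ modulo $\Qb^*$. By \eqref{5.3}, there is $r_0(\eps)$ such that $|U|\leq\exp\big(\eps\max(r,r_0(\eps))\big)$. This proves the Theorem. \qed

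\section{Proof of the Corollary}

Let $K'$ be the splitting field of $G$ over $K$, and $S'$ the set of places of $K'$ above $S$. Then $|S'|\leq m!\,s$. Write $G=aL_1\cdots L_m$, with $a\in K'$ and linear forms $L_i$ over $K'$. For a place $P\notin S'$, let $\ord_PL_i$ be the least order of a coefficient of $L_i$. For a solution $(X,Y)$ we have $\ord_PL_i(X,Y)\geq\ord_PL_i$ for each $i$. By Gauss's lemma,
\[
0=\ord_Pa+\sum_i\ord_PL_i(X,Y)\geq\ord_Pa+\sum_i\ord_PL_i=\ord_PG\geq0 .
\]
So $\ord_PL_i(X,Y)=\ord_PL_i$, which does not depend on the solution. Hence all pairs
\[
\big(L_1(X,Y)/L_3(X,Y),\;L_2(X,Y)/L_3(X,Y)\big)
\]
lie in one coset of $(O_{S'}^*)^2$, a group of rank $\leq2\,m!\,s$ modulo $(k^*)^2$. The two coordinates of such a pair add up to $1$, and they determine $X:Y$. The Corollary follows from the Theorem, applied with $\eps/(2\,m!)$ in place of $\eps$. \qed

\end{document}
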